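\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\aA}{\mathbb A}
\newcommand{\gm}{\mathbb G_m}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\calo}{\mathcal O}
\newcommand{\X}{\mathfrak X}
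\newcommand{\Y}{\mathfrak Y}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\wh}{\widehat}
\newcommand{\eend}{\mathcal End}
\newcommand{\hhom}{\mathcal Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}

\title{Derived equivalences for singular symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Let $X\to Y$ be a projective symplectic resolution of an affine variety. D.~Kaledin proved in \cite[Theorem 1.4]{K1} that, \'etale locally on $Y$, the manifold $X$ carries a vector bundle which is a tilting generator. The derived category of $X$ is then the derived category of an algebra $R$ finite over $Y$. The purpose of this paper is to remove the assumption that $X$ is smooth.

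The assumption is a serious one. Many symplectic singularities have no symplectic resolution, whereas all of them have $\Q$-factorial terminalizations \cite{BCHM}. Nor can it simply be deleted: we give a terminal symplectic fourfold with three quotient singular points for which no such algebra $R$ exists.

What we prove is that the theorem holds for {\em every} symplectic variety $X$ projective and birational over an affine variety, once $\calo_X$ is replaced by a suitable Cohen--Macaulay order $\B$. This order is Morita equivalent to $\calo_X$ at smooth points, and to the usual skew group algebra at quotient singular points. For smooth $X$ we recover Kaledin's theorem. If $X$ has only quotient singularities, we obtain a tilting bundle on the associated orbifold, and a non-commutative crepant resolution of $Y$ in the sense of \cite{V2}. We also show that one algebra $R$ can be made to serve for any two $\Q$-factorial terminalizations of $Y$.

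The closest earlier result is due to I.~Losev \cite{L2}, who constructed Procesi sheaves on the terminalizations of a linear quotient $V/G$, extending \cite{BK2}. There the algebra $R$ is known in advance and has finite global dimension, and neither fact is available in general. Tilting bundles were also constructed by M.~Van den Bergh for possibly singular contractions with one-dimensional fibers \cite{V1}, and by window methods for hypertoric varieties \cite{SV}.

We follow the strategy of \cite{BK2} and \cite{K1}: quantize in positive characteristic, split the resulting algebra, and lift. The recent proof that symplectic singularities are formally conical \cite{XZG} lets us use a grading. However, the count of critical lines in \cite{K1} depends on smoothness, so the proof of generation has to be replaced. We prove a localization theorem in characteristic $0$ by a parity argument. It is an analog of results of \cite{BPW} and \cite{L1} for resolutions. Because of the grading, it involves only finitely many powers of the quantization parameter, and so it can be transferred to characteristic $p$. We split the algebra by showing that it is isomorphic to its opposite, which avoids the computation of its Brauer class (for that, see \cite{BV}).

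Like Kaledin's, our result is local on $Y$ unless $X$ is conical. We do not describe $\B$ at singular points which are not quotient singularities, and we do not claim that it has finite global dimension there.

Section~\ref{stat} contains the statements. In Section~\ref{prem} we reduce to the conical case and construct two quantizations, one in characteristic $0$ and one in characteristic $p$. Section~\ref{est} contains the localization theorem and the comparison of the two quantizations. The main theorem is proved in Section~\ref{pf}. Flops and the counterexample are treated in Section~\ref{add}.

\section{Statements.}\label{stat}

We work over $\C$. A {\em symplectic variety} \cite{Be} is a normal variety $X$ with a symplectic form on its smooth locus which extends to a regular form on a resolution. As in \cite{K1}, we call $X$ {\em convex} if it has a projective birational map $\pi:X\to Y$ to a normal affine variety. Then $Y$ is symplectic too, and $\pi$ is crepant. A convex $X$ is {\em conical} if $\gm$ acts on it so that the form has a weight $w>0$ and $\calo(Y)$ is non-negatively graded with $\calo(Y)_0=\C$.

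Let $U\subset X$ be the open set where $X$ has at worst quotient singularities. It is the coarse space of a canonical smooth Deligne--Mumford stack $\U$, whose stabilizers are trivial in codimension one. We write $j:\U\to X$ for the natural map and for its restrictions to open substacks. If $\B$ is a coherent sheaf of algebras on $X$, then $D(X,\B)$ denotes the derived category of quasicoherent right $\B$-modules.

\begin{defn}\label{tilt}
Let $\E$ be a vector bundle on $\U$, and put $\B=j_*\eend(\E)$. We call $\E$ a {\em tilting generator for $X$} if
\begin{enumerate}
\item each fiber of $\E$ contains every irreducible representation of the stabilizer;
\item $\B$ is maximal Cohen--Macaulay, and $H^i(X,\B)=0$ for $i>0$;
\item $\B$ generates $D(X,\B)$, that is, $R\Gamma(X,\F)=0$ implies $\F=0$.
\end{enumerate}
\end{defn}

Condition (i) says that $j_*\hhom(\E,-)$ identifies sheaves on $\U$ with modules over $\B|_U$. So if $U=X$, a tilting generator for $X$ is a tilting bundle on the stack $\U$ in the usual sense.

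\begin{lemma}\label{equiv}
Let $\E$ be a tilting generator for a convex $X$, and let $R=\End(\E)$. Then $R$ is a maximal Cohen--Macaulay $\calo(Y)$-module, and $R\Gamma$ induces an equivalence
$$
D^b_{coh}(X,\B)\cong D^b(\operatorname{mod}R),
$$
where $\operatorname{mod}R$ is the category of finitely generated right modules.
\end{lemma}

\begin{proof}
The object $\B$ is a compact generator with derived endomorphism algebra $R$, so $D(X,\B)\cong D(R)$. On either side, $\F$ is bounded and coherent exactly when $\bigoplus_i\Ext^i(P,\F)$ is finite over $\calo(Y)$ for all compact $P$. On $X$, this follows from Beilinson's resolution after an embedding into a projective space over $Y$. Finally, the trace form identifies $\B$ with $R\hhom(\B,\omega_X)$, so $R\cong R\mathrm{Hom}(R,\omega_Y)$ by Grothendieck duality.
\end{proof}

Here is our main result.

\begin{theorem}\label{main}
Let $X$ be a convex symplectic variety.
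\begin{enumerate}
\item Every point of $Y$ has an affine \'etale neighborhood $Y_1$ such that there is a tilting generator for $X\times_YY_1$.
\item If $X$ is conical, there is a $\gm$-equivariant tilting generator for $X$ itself.
\end{enumerate}
\end{theorem}

By a {\em symplectic orbifold} we mean a smooth separated Deligne--Mumford stack with trivial generic stabilizer and a symplectic form. It is the canonical stack of its coarse space, and the coarse space is a symplectic variety \cite{Be}. Thus Theorem~\ref{main} and Lemma~\ref{equiv} give the following.

\begin{corr}\label{orb}
A symplectic orbifold whose coarse space is projective and birational over a normal affine variety $Y$ has a tilting bundle, \'etale locally on $Y$. The endomorphism algebra of this bundle is a non-commutative crepant resolution.
\end{corr}

Next, we extend \cite[Theorem 1.6]{K1}.

\begin{theorem}\label{flop}
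Let $X$ and $X^+$ be $\Q$-factorial convex symplectic varieties over the same $Y$, isomorphic in codimension one. For instance, take two $\Q$-factorial terminalizations of $Y$. Then, \'etale locally on $Y$, there are tilting generators for $X$ and $X^+$ with isomorphic endomorphism algebras. In particular, $D^b_{coh}(X,\B)\cong D^b_{coh}(X^+,\B^+)$ locally on $Y$.
\end{theorem}

Finally, the passage from $\calo_X$ to $\B$ cannot be avoided.

\begin{prop}\label{ex}
Let $\mu_3$ act on $\mathbb P^2$ with weights $(0,1,2)$, and let $X=T^*\mathbb P^2/\mu_3$. For no affine \'etale neighborhood $Y_1$ of the vertex of $Y$ is $D^b_{coh}(X\times_YY_1)$ equivalent, linearly over $\calo(Y_1)$, to $D^b(\operatorname{mod}R)$ with $R$ a module-finite $\calo(Y_1)$-algebra. In particular, the variety $X\times_YY_1$ has no tilting bundle.
\end{prop}

\section{Preliminaries.}\label{prem}

\subsection{Leaves and depth.}
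Let $X$ be convex, of dimension $2n$. The varieties $X$ and $Y$ have rational Gorenstein singularities. If $L$ is ample, then $H^i(X,L^m)=0$ for $i>0$ and $m\geq0$, by Kawamata--Viehweg vanishing. We will use the extension theorem of \cite{GKKP}: on a variety with rational Gorenstein singularities, every differential form on the smooth locus extends to a resolution.

By \cite{K2}, a symplectic variety is a finite union of smooth symplectic leaves, along which it is formally a product. Every closed Poisson subvariety is a union of leaves, and so has even dimension. The slice to a leaf of codimension $2$ is a Kleinian singularity. Hence $X\setminus U$ has codimension at least $4$. The leaves in $U$ are the connected components of the strata with a given stabilizer.

Let $\V\subset\U$ be an open substack whose complement in $X$ has codimension at least $4$. If $V$ is a vector bundle on $\V$ and $j_*V$ is maximal Cohen--Macaulay, local cohomology gives
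\begin{equation}\label{depth}
R^1j_*V=R^2j_*V=0,\qquad H^i(\V,V)=H^i(X,j_*V)\quad\text{for }i\leq2.
\end{equation}
In particular, $H^1(\V,\calo)=H^2(\V,\calo)=0$.

If $\B$ has no higher cohomology, condition (iii) of Definition~\ref{tilt} is equivalent to the vanishing of the cones of the maps
\begin{equation}\label{cone}
R\Gamma(\B\otimes L^r)\otimes^{\mathsf L}_R\B\longrightarrow\B\otimes L^r,\qquad r\in\Z.
\end{equation}
Indeed, the cones are killed by $R\Gamma$, and the objects $\B\otimes L^r$ generate. The cones are bounded above and have coherent cohomology. They commute with flat base change on $Y$ and with reduction modulo a non-zero-divisor.

\subsection{Positive weights.}
Suppose that $X$ is conical, with form $\Omega$. Rescaling the action, we assume that $w$ is even. Let $\xi$ be the vector field of the action, and put $\eta=w^{-1}i_\xi\Omega$, so that $d\eta=\Omega$. A hat denotes base change to the completion of $Y$ at the vertex $o$.

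Two standard facts will be used repeatedly, over any field. First, every non-empty closed invariant subset of $X$ meets $\pi^{-1}(o)$. Second, completion is an equivalence on equivariant coherent sheaves (compare \cite[Section 5.2]{K1}). The same holds for $X\times\aA^1$ and the completion along $X\times0$, if the coordinate on $\aA^1$ has positive weight. For formal equivariant sheaves, sections and cohomology always mean the direct sums of their weight spaces.

We also note that
\begin{equation}\label{forms}
H^0(\U,\Omega^2)\ \text{has no negative weights.}
\end{equation}
Indeed, such forms extend to an equivariant resolution of $X$. The open Bia\l ynicki-Birula stratum of the resolution is an affine bundle over a fixed component, with fiber coordinates of positive weight.

The next two lemmas adapt the proof of \cite[Theorem 1.8]{K1}.

\begin{lemma}\label{alg}
Let $X$ be conical. A coherent sheaf $\F$ on $\wh X$ to which the derivation $\xi$ lifts comes from an equivariant coherent sheaf on $X$.
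\end{lemma}

\begin{proof}
Let $L$ be ample and equivariant, and let $M=H^0(\F\otimes L^r)$. The real parts of the eigenvalues of $\xi$ on $\m_o^iM/\m_o^{i+1}M$ tend to infinity with $i$. So $M$ is the product of its generalized eigenspaces, and these are finite-dimensional. Their direct sum over all $r\geq0$ is a module over the homogeneous coordinate ring of $X$, graded by $\C$, whose completion defines $\F$. Shifting the grading on each coset of $\Z$ makes it integral.
\end{proof}

\begin{lemma}\label{conic}
Near any closed point $y\in Y$, a convex symplectic variety $X\to Y$ is \'etale locally isomorphic to a conical one $X_0\to Y_0$ near its vertex.
\end{lemma}

\begin{proof}
By \cite[Theorem 6.2]{XZG}, the completion $\wh Y$ at $y$ is the completion of an affine conical symplectic variety $Y_0$. By the extension theorem, the forms $\eta$ and $\Omega$ of $Y_0$ are regular on the smooth locus of $\wh X$. Since $\pi$ is crepant, $\Omega$ is non-degenerate there. Hence $\xi$ lifts to the normal scheme $\wh X$. It also lifts to a very ample bundle $L$, since $H^1(\calo)=0$.

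As in the previous proof, $\xi$ has an eigenvector $s\in H^0(\wh X,L^{-1})$. The ideal $s\cdot H^0(\wh X,L)$ is stable under $\xi$, so it is the completion of a homogeneous ideal on $Y_0$. Its blow-up is $\wh X$. Let $X_0$ be the blow-up of the homogeneous ideal. It is normal and crepant over $Y_0$ near the central fiber, hence everywhere. Artin approximation \cite{A}, applied to the map $\wh Y\to Y_0$ together with the isomorphism $\wh X\cong\wh X_0$, finishes the proof.
\end{proof}

Definition~\ref{tilt} is stable under \'etale base change on $Y$. So it remains to prove Theorem~\ref{main}(ii). From now on $X$ is conical, and $L$ is an equivariant very ample line bundle whose section ring is generated in degree one.

\subsection{Twistor deformations.}
A {\em quantization} of $\U$ over a field $k$ is an \'etale sheaf $\A$ of flat complete $k[[h]]$-algebras with $\A/h=\calo_\U$, such that $h^{-1}[-,-]$ induces the Poisson bracket. Put $\Gamma=\gm\times\{1,\iota\}$. We call $\A$ {\em symmetric} if $\Gamma$ acts on it as follows: $\gm$ extends the given action and gives $h$ weight $w$, while $\iota$ is an anti-involution which is the identity modulo $h$ and sends $h$ to $-h$.

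By \eqref{depth}, an equivariant line bundle $P$ lifts to an equivariant locally free left $\A$-module, uniquely up to isomorphism. We denote this module by $\QQ(P)$.

\begin{prop}\label{tw}
There is a $\Gamma$-equivariant sheaf of graded algebras $\CC=\bigoplus_{m\in\Z}\CC_m$ on $\U$, with sections $t,h$ of $\CC_0$ of weight $w$, such that
\begin{enumerate}
\item $h$ is central, $\CC/h$ is commutative, and $[t,c]=mhc$ for $c\in\CC_m$;
\item each $\CC_m$ is complete and flat over $\C[[t,h]]$, and $\CC/(t,h)=\bigoplus L^m$;
\item $\A=\CC_0/t$ is a symmetric quantization.
\end{enumerate}
\end{prop}

\begin{proof}
We use the method of Harish-Chandra torsors \cite[Sections 2--4]{BK1}. These torsors satisfy \'etale descent, so the method applies to $\U$.

Let $D$ be the formal Weyl algebra in variables $x_1,\dots,x_n,y_1,\dots,y_n$, written with the Moyal product, and let $\mathsf A=D/h$. Let $\eta_0$ be the $Sp_{2n}$-invariant primitive of the standard form. Put
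$$
C=\bigoplus_mD[[t]]u^m,\qquad tu=u(t+h),
$$
where $t$ and $u$ commute with $D$. We give $x_i,y_i$ weight $w/2$, we give $t,h$ weight $w$, and we give $u$ weight $0$. The anti-involution $\iota$ fixes $x_i,y_i,t,u$.

The Lie algebra $\g=h^{-1}D[[t]]$ acts on $C$ by commutators. It belongs to a Harish-Chandra pair $\langle G,\g\rangle$ acting on $C$, where $\operatorname{Lie}G$ consists of the elements with no terms $h^{-1}x_i$, $h^{-1}y_i$. The reductive part of $G$ is $Sp_{2n}\times\gm$, the second factor being generated by $t/h$. The ideals $\g^r=h^{-1}(t,h)^rD[[t]]$ filter this pair. We have
$$
\g/\g^2=\mathsf A\ltimes(\mathsf At\oplus\mathsf Ah),
$$
and for $r\geq2$ the quotient $\g^r/\g^{r+1}$ is a sum of copies of the module $\mathsf A$.

Consider the triples consisting of formal Darboux coordinates at a point of $\U$, a formal function $f$ with $\eta=\eta_0+df$, and a formal trivialization of $L$. They form a $\Gamma$-equivariant Harish-Chandra torsor with Lie algebra $\mathsf A\ltimes\mathsf At$. It induces a torsor for $\g/\g^2$.

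The flat bundle associated to $\mathsf A$ is the jet bundle of $\calo_\U$, whose de Rham complex is a resolution of $\calo_\U$. So the obstruction to lifting from $\g/\g^r$ to $\g/\g^{r+1}$ lies in a sum of copies of $H^2(\U,\calo)=0$. Since $\Gamma$ is linearly reductive, the equivariant obstruction vanishes too. We obtain an equivariant $\langle G,\g\rangle$-torsor.

Let $\CC$ be the sheaf of flat sections of the bundle associated to $C$. The graded pieces of the $(t,h)$-adic filtration on this bundle are sums of jet bundles of the $L^m$. This gives (ii), and the other properties are inherited from $C$.
\end{proof}

By \eqref{depth}, the sheaf $j_*(\CC/h)$ defines a flat formal deformation of $(X,L)$. It is algebraized by the flat $\C[t]$-scheme
$$
\X=\Proj\bigoplus_{m\geq0}H^0(\CC_m/h),
$$
which is projective over a flat deformation $\Y$ of $Y$. This is the analog of the twistor deformation in \cite{K1}.

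\begin{lemma}\label{aff}
The scheme $\X\setminus X$ is affine.
\end{lemma}

\begin{proof}
By equivariance, it suffices to show that the fiber $X_1$ at $t=1$ contains no complete curve. This fiber has rational Gorenstein singularities by \cite{E}. Its Poisson bracket is non-degenerate on the smooth locus, since a degeneracy divisor would specialize to one on $X$.

For a local function $f$ on $\X\setminus X$ and a local section $s$ of $\calo(1)$, put
$$
\nabla_{df}\,s=\{f,s\}-\frac{\xi(f)}{wt}\,s.
$$
This is a derivation in $f$, and it vanishes for $f=t$. It therefore defines a connection on $\calo(1)$ over the smooth locus of $X_1$. Apply the extension theorem to the local connection forms. We get a regular connection on the pullback of $\calo(1)$ to a resolution of $X_1$. So the ample bundle $\calo(1)$ has degree $0$ on every complete curve in $X_1$, and there are no such curves.
\end{proof}

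\subsection{Quantization in positive characteristic.}
Let $k=\overline{\mathbb F}_p$, with $p$ odd. Write $\U_k$ for a reduction of $\U$, and $F:\U_k\to\U'$ for the relative Frobenius map. Let $A_h$ be the Weyl algebra over $k[[h]]$ modulo the central elements $x_i^p,y_i^p$, and put $A_0=A_h/h$. The algebra $A_h[h^{-1}]$ is a matrix algebra of size $p^n$.

We need the following local results of \cite[Section 3]{BK3}, which are also recalled in \cite{BV}.
\begin{itemize}
\item Let $G_0$ be the group scheme of automorphisms of $A_0$ which preserve $\eta_0$ modulo exact forms. Locally in the flat topology of $\U'$, the algebra $F_*\calo$ with the class of $\eta$ is isomorphic to $A_0$ with the class of $\eta_0$. These isomorphisms form a $G_0$-torsor.
\item The group scheme $G=\operatorname{Aut}(A_h)$ surjects onto $G_0$, and the kernel consists of the inner automorphisms. So if $G^r$ is the subgroup acting trivially modulo $h^r$, then $G^1/G^2=A_0^\times/\gm$, and $G^r/G^{r+1}=A_0/\mathbb G_a$ for $r\geq2$.
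\end{itemize}

\begin{prop}\label{qua}
Assume that $\U_k$ is Frobenius split and that $H^i(\U_k,\calo)=0$ for $i=1,2$. Then $\U_k$ has a symmetric quantization $\A_k$ which is an equivariant $\calo_{\U'}[[h]]$-algebra, locally isomorphic to $A_h$ in the flat topology. The quantization constructed below does not depend on choices, up to isomorphism.
\end{prop}

\begin{proof}
The group $\Gamma$ acts on $A_h$, hence on $G$, and the $G_0$-torsor is $\Gamma$-equivariant. The element $\iota$ acts trivially on $G_0$, and by inversion on $G^1/G^2$. The latter group is killed by $p$, so it is uniquely $2$-divisible. Hence $(G/G^2)^\iota\to G_0$ is an isomorphism. This gives a canonical equivariant lift of the torsor to $G/G^2$.

Further lifts are obstructed by $H^2(\U',F_*\calo/\calo)$ and classified by $H^1(\U',F_*\calo/\calo)$. Both groups vanish, because $F_*\calo/\calo$ is a direct summand of $F_*\calo$. As $\Gamma$ is linearly reductive, there is a unique equivariant lift to $G$. Let $\A_k$ be the associated form of $A_h$.
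\end{proof}

\section{Estimates.}\label{est}

\subsection{Critical parameters.}
Here the field is $\C$, and $\A=\CC_0/t$.

\begin{prop}\label{loc}
Let $P$ be an equivariant line bundle on $X$. For all but finitely many integers $m$, there are finitely many homogeneous maps
$$
u_s:\QQ(L^m\otimes P)\to\QQ(L^m),\qquad v_s:\QQ(L^m)\to\QQ(L^m\otimes P)
$$
such that $\sum_sv_su_s=h^d$ for some $d\geq0$.
\end{prop}

\begin{proof}
Lift $P$ to an equivariant locally free left $\CC_0$-module $\PP$. The graded algebra $B=\End(\PP)$ is free over its central subalgebra $\C[t,h]$, and $B/h=\calo(\Y)$. Let $J\subset B$ be the two-sided ideal of endomorphisms which factor through a finite sum of copies of $\CC_0$.

It suffices to find a non-zero homogeneous $b(t,h)\in J\cap\C[t,h]$. Indeed, $\QQ(L^m)=\CC_m/t\CC_m$ is a right $\CC_0$-module on which $t$ acts by $-mh$. Tensoring with it takes $\PP$ to $\QQ(L^m\otimes P)$, and takes $b$ to $b(-m,1)h^d$.

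\smallskip
{\em Step 1: the image of $J$ in $B/h$ contains a power of $t$.} Let $\M$ be the direct image on $X$ of either $\hhom(\PP,\CC_0)$ or $\hhom(\CC_0,\PP)$. Then $\M/h$ comes from a line bundle on $\X$. The graded $B$-module $H=H^1(\M)$ is bounded below, and $H/hH\subset H^1(\M/h)$. So $H$ is finitely generated, and by Lemma~\ref{aff} a power of $t$ kills $H/hH$.

Let $T\subset H$ be the submodule of elements killed by a power of $h$. Then $T/hT\subset H/hH$, so a power of $t$ kills $T$. The cokernel of $H^0(\M)\to H^0(\M/h)$ lies in $T$. Thus every section of $\M/h$ lifts after multiplication by a power of $t$. The claim follows, since on the affine scheme $\X\setminus X$ every line bundle is a summand of a free sheaf.

\smallskip
{\em Step 2: parity.} Put $B_1=B/(h-1)$. This is a filtered algebra with $\gr B_1=\calo(\Y)$. Suppose that $b$ does not exist. Then the quotient $Q$ of $B_1/JB_1$ by its $\C[t]$-torsion is a non-zero algebra. Let $g$ be its grade as a left module, that is, the least integer with $\Ext^g_{B_1}(Q,B_1)\neq0$.

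We use the following theorem \cite{Bj}. If the associated graded of a non-negatively filtered algebra is a finitely generated commutative Gorenstein domain, then the grade of a finitely generated module $M$ is the codimension of the support of $\gr M$.

The support of $\gr Q$ is a Poisson subvariety of $\Y$, and by Step 1 it lies in $Y$. So it has even dimension. Since $\dim\Y=2n+1$, the number $g$ is {\em odd}.

For $a\in\C$, multiplication by $t-a$ is injective on $Q$. By additivity of multiplicities, $Q/(t-a)Q$ has smaller dimension than $Q$, and so has grade greater than $g$. Hence $t-a$ is injective on $\Ext^g_{B_1}(Q,B_1)$. It follows that $Q\otimes_{\C[t]}\C(t)$ also has grade $g$ over $B_1\otimes_{\C[t]}\C(t)$.

This last algebra has a filtration with $\C(t)$ in degree $0$ and with associated graded $\calo(Y)\otimes\C(t)$. Its Rees algebra is obtained from $B$ by substituting $t=\tau h$, with $\tau$ a transcendental scalar. The support of our quotient is now a Poisson subvariety of $Y_{\C(t)}$. So $g$ is {\em even}, a contradiction.
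\end{proof}

\subsection{Comparison at finite order.}

\begin{lemma}\label{uniq}
Let $M\geq2$ and $p>Mw$. Assume that $H^1(\U_k,\calo)=0$ and that \eqref{forms} holds for $\U_k$. Then any two symmetric quantizations of $\U_k$ defined modulo $h^{M+1}$ are equivariantly isomorphic modulo $h^M$.
\end{lemma}

\begin{proof}
Modulo $h^2$, the eigenspaces of $\iota$ identify both algebras with $\calo\oplus h\calo$, with product $fg+\frac h2\{f,g\}$. Suppose that an equivariant isomorphism $\varphi$ is given modulo $h^r$, where $2\leq r<M$. Lift it locally to a linear map, and define a bivector $\beta$ by
$$
[\varphi f,\varphi g]-\varphi[f,g]=h^r\beta(f,g)\mod h^{r+1}.
$$
The bivector does not depend on the lift, so it is global. The corresponding $2$-form has weight $(2-r)w$. For $r>2$ it vanishes by \eqref{forms}. For $r=2$, applying $\iota$ gives $\beta=-\beta$.

On an affine chart, the failure of the lift to be multiplicative is thus a symmetric Hochschild cocycle. It is a coboundary, by smoothness. So $\varphi$ extends locally to isomorphisms $\varphi_i$ modulo $h^{r+1}$.

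On overlaps these differ by $1+h^r\zeta_{ij}$, with $\zeta_{ij}$ vector fields. The corresponding $1$-forms define a class $c\in H^1(\U_k,\Omega^1)$ of weight $(1-r)w$. The bivectors $\beta_i$ attached to the $\varphi_i$ at the next order differ, up to sign, by the derivatives of the Poisson bivector along the $\zeta_{ij}$. Hence $dc=0$ in $H^1(\U_k,\Omega^2)$. Also $i_\xi c\in H^1(\U_k,\calo)=0$. By Cartan's formula,
$$
(1-r)w\,c=d\,i_\xi c+i_\xi\,dc=0,
$$
so $c=0$. The global extensions of $\varphi$ form a non-empty affine space, on which the linearly reductive group $\Gamma$ has a fixed point.
\end{proof}

\section{Proofs.}\label{pf}

\subsection{Reduction.}\label{red}
We make three choices over $\C$, in the following order.

First, put $K_0=\calo_X$ and choose equivariant exact sequences of vector bundles
\begin{equation}\label{res}
0\to K_{r+1}\to V_r\otimes L^{-a_r}\to K_r\to0,\qquad 0\leq r\leq2n.
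\end{equation}
Here the $V_r$ are representations of $\gm$, we have $a_r>0$, and $H^1(K_r\otimes L^{a_r})=0$. Let $N$ be the largest of the $a_r$.

Second, choose $m$ and maps $u_s,v_s$ as in Proposition~\ref{loc} for each of the bundles $P=L^i$, $0<i<N$.

Third, choose $M\geq2$ greater than all the exponents $d$, and so large that the groups $H^1(X,P^{\pm1})$ have no weights $\leq a-Mw$ whenever $a$ is the weight of one of the maps $u_s,v_s$.

Modulo $h^{M+1}$, the algebra $\A$, the modules and the maps are given on a finite \'etale cover by finitely many polydifferential operators. So all our data are defined over a finitely generated subring $O\subset\C$ which is smooth over $\Z$. After localizing $O$, the following holds for every homomorphism $O\to k=\overline{\mathbb F}_p$.
\begin{itemize}
\item The varieties $X_k$ and $Y_k$ are normal and Cohen--Macaulay, $\U_k$ is a smooth tame symplectic stack with coarse space $U_k$, and $X_k\setminus U_k$ has codimension at least $4$.
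\item The closures of the leaves of $U$ are flat over $O$, and their fibers are integral and meet $U_k$.
\item The higher cohomology of $\calo_{X_k}$ vanishes. Property \eqref{forms} and the cohomological conditions in the three choices persist.
\item We have $p>Mw$, and $p>|G_x|^3$ for all stabilizers $G_x$.
\item The stack $\U_k$ is Frobenius split.
\end{itemize}
For the last point, $Y_k$ is Gorenstein and $F$-rational by \cite{H}, hence Frobenius split. A splitting is a function on $Y_k$ times $(\Omega^n)^{1-p}$, so it is regular on $\U_k$.

Fix such a homomorphism, and let $\A_k$ be as in Proposition~\ref{qua}. A prime denotes the Frobenius twist. By \eqref{depth}, the sheaf $j_*\A_k$ is a flat formal deformation of $F_*\calo_{X_k}$. It comes from an equivariant coherent algebra $\D$ on $X'\times\aA^1$, where $\aA^1=\Spec k[h]$. Similarly, $j_*\QQ(L^i)$ comes from a locally free $\D$-module $\LL_i$ of rank one.

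The algebras $\D$ and $\eend_\D(\LL_m)$ are maximal Cohen--Macaulay and have no higher cohomology, because this is so at $h=0$. Write $\D_c$ for the fiber of $\D$ at $h=c$, and $\LL$ for the fiber of $\LL_m$ at $h=1$.

\begin{prop}\label{gen}
The module $\LL$ generates the derived category of quasicoherent left $\D_1$-modules on $X'$.
\end{prop}

\begin{proof}
By Lemma~\ref{uniq}, $\A_k/h^M$ is the reduction of $\A/h^M$. So the maps $u_s,v_s$ are defined over $\A_k$ modulo $h^M$. The obstruction to lifting a map of weight $a$ from order $r$ to order $r+1$ lies in the weight $a-rw$ part of $H^1(X_k,P^{\pm1})$. This part vanishes for $r\geq M$, so the maps lift to all orders.

The endomorphism $\sum v_su_s-h^d$ has weight $dw$ and is divisible by $h^M$. It is zero, since $\calo(Y_k)$ has no negative weights. Thus at $h=1$ the modules $\LL_m,\dots,\LL_{m+N-1}$ are summands of sums of copies of $\LL$.

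Now twist \eqref{res} by any $L^i$. The surjections lift one after another to $\D$-modules, because $H^1(K_r\otimes L^{a_r})=0$. We obtain an exact sequence
$$
0\to\mathcal K\to\PP_{2n}\to\dots\to\PP_0\to\LL_i\to0,
$$
where $\PP_r$ is a sum of copies of $\LL_{i-a_r}$. Its class lies in $H^{2n+1}(\hhom_\D(\LL_i,\mathcal K))=0$. So $\LL_i$ is a summand of the complex $\PP_\bullet$.

By induction, at $h=1$ every $\LL_i$ with $i\geq m$ lies in the thick subcategory generated by $\LL$. By uniqueness of lifts, $\LL_{m+pr}\cong\LL_m\otimes(L')^r$. These modules with $r\geq0$ generate, since $L'$ is ample.
\end{proof}

\subsection{Splitting.}
Let $\D^\sharp$ be the reflexive sheaf of algebras on $\U'\times\aA^1$ which agrees with $\D$ over the smooth locus of $X'$. Then $\D=j_*\D^\sharp$. We use the same notation for the other Cohen--Macaulay algebras below.

The completion of $\D^\sharp$ along $h=0$ is $\A_k$. To see this, pass to a complete local ring of a chart. The stabilizer acts freely in codimension one, so an equivariant free module is the reflexive pullback of its invariants.

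Call a closed subset of $X'$, or of one of the other models of $X$ and $\wh X$ below, {\em small} if it has codimension at least $4$ and does not contain the closure of any leaf of $U$. Call an Azumaya algebra on a stack {\em full} at a point $x$ if every non-zero $G_x$-equivariant module over its fiber has a non-zero invariant vector. For $\eend(\E)$ this is condition (i) of Definition~\ref{tilt}. Fullness is an open condition: in a chart, it says that the averaging idempotent generates the crossed product with the stabilizer as a two-sided ideal.

\begin{prop}\label{split}
Over $\wh X'$ we have $\D_1\cong\D_1^{opp}$. Outside a small subset of $\wh X'$, the algebra $\D_1^\sharp$ is the endomorphism algebra of a vector bundle of rank $p^n$, and it is full.
\end{prop}

\begin{proof}
Consider the largest open subset of $U'\times\aA^1$ on which $\D^\sharp$ is locally free, and Azumaya away from $h=0$. It contains $U'\times0$. Its complement $Z\subset X'\times\aA^1$ is $\gm$-invariant, and $Z_0=X'\setminus U'$. Every component of $Z$ meets $h=0$, so $\dim Z_c\leq\dim Z_0$. If $Z_c$ contained a leaf for some $c\neq0$, then $Z$ would contain the product of this leaf with $\aA^1$. Hence $Z_c$ is small.

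Let $\V_c\subset\U'$ be its complement, where $c\neq0$. By \eqref{depth}, both $H^1(\V_c,\D_c^\sharp)$ and $H^2(\V_c,\calo)$ vanish. Therefore
\begin{equation}\label{rigid}
H^1(\V_c,\D_c^\sharp/\calo)=0.
\end{equation}
This group contains the obstructions to extending an isomorphism of Azumaya algebras. So $\D^\sharp$ is isomorphic to the constant family on all infinitesimal neighborhoods of $\V_c\times\{c\}$, compatibly. Taking direct images gives the same statement for $\D$ along $X'\times\{c\}$.

By Grothendieck's existence theorem and Artin approximation, $\D$ is constant in $h$ over an \'etale neighborhood of $(o,c)$ in $Y'\times\aA^1$. Thus over $\wh X'$ we have $\D_c\cong\D_{c'}$ for all but finitely many $c'$. Taking $c=\pm1$ gives $\D_1\cong\D_{-1}$. On the other hand, $\iota$ gives $\D_{-1}\cong\D_1^{opp}$.

The Brauer class of $\D_1^\sharp$ on $\wh\V_1$ is therefore killed by $2$. It is also killed by the degree $p^n$, which is odd. So $\D_1^\sharp=\eend(E)$ on $\wh\V_1$ for a vector bundle $E$.

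It remains to check fullness. Let $\chi$ be the Brauer character of $G_x$ on the fiber $E_x$. The representation of $G_x$ on the fiber of $\D^\sharp$ does not change from $h=0$ to $h=1$. At $h=0$ it is the fiber of $F_*\calo$. Hence
$$
|\chi(g)|^2=\prod_{i=1}^{2n}(1+\zeta_i+\dots+\zeta_i^{p-1}),
$$
where the $\zeta_i$ lift the eigenvalues of $g$ on the cotangent space. If $g\neq1$, some $\zeta_i$ differs from $1$, and so $|\chi(g)|^2\leq|G_x|\,p^{2n-1}$. The multiplicity of an irreducible representation $\rho$ in $E_x$ is thus at least
$$
\frac{\dim\rho}{|G_x|}\left(p^n-|G_x|^{3/2}p^{n-1/2}\right),
$$
which is positive.
\end{proof}

\subsection{Lifting.}

\begin{proof}[Proof of Theorem~\ref{main}]
Identify $X'$ with $X_k$ as schemes, and let $W$ be the ring of Witt vectors of $k$. Since $O$ is smooth over $\Z$, the map $O\to k$ has an injective lift $O\to W$: choose algebraically independent lifts of \'etale coordinates. Extend the inclusion $O\subset\C$ to an embedding $W\subset\C$. Put $S=\prod_d\calo(Y_W)_d$, and let $\wh X_W$ be the base change of $X_W$ to this complete local ring.

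\smallskip
{\em Step 1: lifting the algebra.} By \eqref{depth}, $H^2(\wh\V_1,\eend(E))=0$. So $E$ has compatible lifts $E_r$ modulo $p^r$. Since $R^1j_*\eend(E)=0$, the algebras $j_*\eend(E_r)$ are compatible flat lifts of $\D_1$. They come from a coherent algebra $\D_W$ on $\wh X_W$, which is maximal Cohen--Macaulay. By \eqref{rigid}, the isomorphism $\D_1\cong\D_1^{opp}$ lifts, so $\D_W\cong\D_W^{opp}$.

As before, the completion of $\D_W^\sharp$ along $\wh\V_1$ is given by the algebras $\eend(E_r)$. Hence $\D_W^\sharp$ is Azumaya and full on an open set containing $\wh\V_1$. The complement of this set is small, since each of its components meets the special fiber.

The algebra $\eend_{\D_1}(\LL)$ has no higher cohomology. So $\LL$ lifts to a locally free $\D_W$-module $\LL_W$ of rank one. The algebra $\B_W=\eend_{\D_W}(\LL_W)$ is locally isomorphic to $\D_W^{opp}$, and it has no higher cohomology by Nakayama's lemma. The cones \eqref{cone} for $\B_W$ vanish modulo $p$ by Proposition~\ref{gen}. So they vanish, again by Nakayama's lemma.

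\smallskip
{\em Step 2: passing to $\C$.} The map $S\to\wh\calo_{Y,o}$ is flat, with Cohen--Macaulay fibers. By base change we get a maximal Cohen--Macaulay algebra $\wh\B$ on $\wh X$, with no higher cohomology, which generates $D(\wh X,\wh\B)$.

The algebra $\wh\B^\sharp$ is Azumaya and full on an open substack $\V$ with small complement. Here we use that the closure of a leaf stays irreducible in $\wh X_W$, because the completion of a graded domain is a domain. Its generic point therefore lies in the open set of Step 1.

The Brauer class of $\wh\B^\sharp$ is, up to sign, the pullback of that of $\D_W^\sharp$. It is killed by $2$ and by $p^n$. So $\wh\B^\sharp=\eend(\wh\E)$ for a vector bundle $\wh\E$ on $\V$.

\smallskip
{\em Step 3: extending to $X$.} By \eqref{depth}, $H^1(\V,\eend(\wh\E))=0$. So $\xi$ lifts to $\wh\E$, and to the reflexive sheaf $j_*\wh\E$. By Lemma~\ref{alg}, this sheaf comes from an equivariant reflexive sheaf on $X$. Let $\E$ be the corresponding reflexive sheaf on $\U$, and put $\B=j_*\eend(\E)$.

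The completion of $\B$ is $\wh\B$. The non-Cohen--Macaulay locus of $\B$, its higher cohomology and the cones \eqref{cone} are all equivariant, and they vanish after completion. So $\B$ satisfies (ii) and (iii) of Definition~\ref{tilt}. For the same reason, $\E$ is locally free and satisfies (i) outside a small subset of $X$.

\smallskip
{\em Step 4: the remaining orbifold points.} Apply \eqref{depth} over an affine open subset of $X$. It shows that every Hamiltonian vector field there lifts to $\E$, first outside the small subset and then everywhere, by reflexivity. Such a vector field preserves the Fitting ideals of $\E$. So the locus in $U$ where $\E$ is not locally free is a Poisson subvariety, that is, a union of leaves. It is contained in a small subset, so it is empty.

Finally, the representation of the stabilizer on the fiber of $\E$ is locally constant along each leaf. Condition (i) holds at some point of every leaf, so it holds everywhere. This proves part (ii) of the theorem. Part (i) follows by Lemma~\ref{conic}.
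\end{proof}

\section{Addenda.}\label{add}

\subsection{$D$-equivalence.}

\begin{proof}[Proof of Theorem~\ref{flop}]
Choose ample bundles $L$ on $X$ and $L^+$ on $X^+$. After passing to powers, each extends to a line bundle on the other variety. The proof of Lemma~\ref{conic} applies to both varieties at once, so we may assume that they are conical and the bundles are equivariant. By Artin approximation, it suffices to identify the completions of the two algebras at the vertex.

Let $T\subset Y$ be the closed set over which $X$ and $X^+$ differ. Hamiltonian vector fields on $Y$ lift to both varieties, so $T$ is a union of leaves. It has no component of codimension $2$, since normal surfaces have no small modifications. Hence $T$ has codimension at least $4$.

Let $X^o$ be the common preimage of $Y\setminus T$, and let $\U^o$ be the part of $\U$ over it. The complement of $X^o$ in either variety contains no divisor. Indeed, on an exceptional divisor the symplectic form is generically pulled back from the image \cite[Section 2]{K2}, and its kernel has rank one. So the image has codimension $2$. Moreover, for $i=1,2$ we have
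$$
H^i(\U^o,\calo)=H^i(X^o,\calo)=H^i(Y\setminus T,\calo)=0.
$$

In Subsection~\ref{red}, choose $N$ large enough for both $(X,L)$ and $(X^+,L^+)$. Apply Proposition~\ref{loc} on $X$ also to the bundles $(L^+)^i$, $0<i<N$, and choose $M$ and $p$ accordingly.

The vanishing above shows that the two quantizations of Proposition~\ref{qua} agree on $\U^o_k$, and so do the modules $\QQ(-)$. The maps $u_s,v_s$ therefore extend to $\U^+_k$ by Hartogs' theorem. The proof of Proposition~\ref{gen}, with the bundles $L^m\otimes(L^+)^i$ in place of the $L^{m+i}$, shows that $\QQ(L^m)$ also gives a generator on $X^+$. The rest of Section~\ref{pf} then produces tilting generators for both varieties.

We compare their endomorphism algebras. In characteristic $p$, the algebraizations of $\eend(\QQ(L^m))$ agree over $X^o$, since the sections of their twists by the ample bundles $(L')^r$ can be computed on $X^o$. Let $\B_1$ be their common fiber at $h=1$. Its global sections deform $F_*\calo_{Y_k}$, so they are maximal Cohen--Macaulay. As above, this gives $H^1(X^o,\B_1)=0$.

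Hence \eqref{rigid} holds for $\B_1$ over $X^o$. The two lifts of $\B_1$ are thus isomorphic over $\wh X^o$ modulo every power of $p$, compatibly. Taking global sections and passing to the limit identifies the two endomorphism algebras over $S$, and hence over $\wh\calo_{Y,o}$.
\end{proof}

\subsection{A variety with no tilting bundle.}
The obstruction below is torsion in the Grothendieck group. For singular surfaces it was studied in \cite{KKS}.

\begin{proof}[Proof of Proposition~\ref{ex}]
The variety $X$ is conical and has three isolated quotient singularities. Its reduced central fiber is $\Sigma=\mathbb P^2/\mu_3$. The invariant cubics $x_0^3,x_1^3,x_2^3,x_0x_1x_2$ identify $\Sigma$ with the normal cubic surface $abc=d^3$.

A linear equivalence would match the subcategories of objects supported over the chosen point of $Y_1$. For $R$, the Grothendieck group of this subcategory is free on the simple modules. For $X$, it is the Grothendieck group $G_0(\Sigma)$ of coherent sheaves on $\Sigma$, by d\'evissage. So it suffices to find torsion in $G_0(\Sigma)$.

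Consider the lines $\ell_a=\{a=d=0\}$ and $\ell_b=\{b=d=0\}$, and let $q$ be their common point. The structure sheaf of the plane section $a=0$ is filtered by $\calo_{\ell_a}$, $\calo_{\ell_a}(-1)$ and $\calo_{\ell_a}(-2)$. Its class is therefore $3[\calo_{\ell_a}]-3[\calo_q]$. The same holds with $b$ in place of $a$. Hence $[\calo_{\ell_a}]-[\calo_{\ell_b}]$ is killed by $3$.

The first Chern class of this element is the Weil divisor class of $\ell_a-\ell_b$. It is not zero, because at the $A_2$-point $(0:1:0:0)$, which does not lie on $\ell_b$, the line $\ell_a$ generates the local class group $\Z/3$.
\end{proof}

\end{document}
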